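# The optimal dimensional constant in the stability of the Brunn–Minkowski inequality for convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in the Figalli–Maggi–Pratelli stability inequality for convex bodies in $\mathbb R^d$ is $(1/8+o(1))d^{-2}$. This settles a conjecture of Harutyunyan, who predicted the order $d^{-2}$. The best previous lower bound had order $d^{-5}$. We also determine the asymptotically optimal stability constants in the anisotropic isoperimetric inequality for convex bodies and in the Prékopa–Leindler inequality for log-concave functions.

## 1. Introduction

For convex bodies $K,L\subset\mathbb R^d$ of volume one, put
$$A(K,L)=\min_v|K\triangle(L+v)|=2-2\max_v|K\cap(L+v)|.$$
For general bodies, define $A$ after dilating each to volume one, and let $\sigma=\max\{|K|/|L|,|L|/|K|\}$. For $d\ge2$, let $\gamma_d$ be the largest constant such that all convex bodies in $\mathbb R^d$ satisfy
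$$|K+L|^{1/d}\ge\big(|K|^{1/d}+|L|^{1/d}\big)\Big(1+\frac{\gamma_d}{\sigma^{1/d}}A(K,L)^2\Big).\tag{1}$$

### Previous results

We follow the survey [B].

- Figalli, Maggi and Pratelli [FMP] proved $\gamma_d\ge cd^{-14}$.
- Segal [S] obtained $cd^{-7}$.
- Kolesnikov and Milman [KM] obtained $cd^{-5.5}$. Their estimate involves the Kannan–Lovász–Simonovits constant. With the recent proof of the KLS conjecture (see [BKL]), it gives $cd^{-5}$.

Harutyunyan [H] showed that $\gamma_d=O(d^{-2})$ and conjectured that this is the true order. Segal had observed that such a bound would follow from Dar's conjecture [D], which is known in the plane [XL] and open in higher dimensions.

For the Prékopa–Leindler inequality, Figalli, van Hintum and Tiba [FHT] proved stability with the sharp exponent and a dimension-dependent constant.

### New results

Throughout, $C$ and the constants in $O(\cdot)$ are absolute.

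**Theorem 1.** For every $d\ge2$,
$$\frac1{1+Cd^{-1/3}}\le 8d^2\gamma_d\le\frac d{d-1}.$$

This follows from part (a) of the next theorem. Write $V_1(K,L)$ for the mixed volume $V(K,\dots,K,L)$, so that $dV_1(K,L)$ is the anisotropic perimeter of $K$ with respect to $L$. For log-concave $f_0,f_1$ and $0<t<1$, put
$$f_t(z)=\sup\{f_0(x)^{1-t}f_1(y)^t:(1-t)x+ty=z\}.$$

**Theorem 2.** Let $\varepsilon>0$ and $\Lambda=1+C\min\{\varepsilon,1/d\}^{1/3}$. Let $K,L\subset\mathbb R^d$ be convex bodies of volume one, and let $f_0,f_1$ be log-concave probability densities on $\mathbb R^d$.

(a) If $|(K+L)/2|\le e^{d\varepsilon^2}$, then $A(K,L)\le\Lambda\sqrt8\,d\varepsilon$.

(b) If $V_1(K,L)\le1+\varepsilon^2$, then $A(K,L)\le\Lambda\sqrt2\,d\varepsilon$.

(c) If $\int f_{1/2}\le e^{d\varepsilon^2}$, then $\inf_v\|f_0-f_1(\cdot-v)\|_1\le\Lambda\sqrt{32d(d+1)}\,\varepsilon$.

As $\varepsilon\to0$, the constants in (a) and (b) are optimal in every even dimension, and the constant in (c) is optimal up to the factor $\sqrt{1+1/d}$. We do not prove Dar's conjecture itself.

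### Method and credit

Campos, van Hintum, Morris and Tiba [CHMT] bound the overlap $|K\cap(-K)|$ by passing from a sum of two random points to a sum of many. They control the density of the long sum at its centroid by a second-moment estimate and Fradelizi's inequality.

We apply this idea to the overlap of two different bodies. The density at zero of a sum of $k$ copies is a normalised volume of the section $\{z_1+\dots+z_k=0\}$ of a product. This section has permutation symmetry even when the original body has no symmetry. An exponential weight is also constant on it, so bodies and log-concave functions can be treated together.

The symmetry lets us use the following form of the logarithmic Brunn–Minkowski inequality.

**Proposition 3.** Let $\Gamma$ be a finite orthogonal group on $\mathbb R^n$ with no nonzero fixed vector. Let $(\ell_j,r_j)$ be a finite family of pairs, each consisting of a linear functional and a real number, and suppose that $\Gamma$ permutes this family. If the sets
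$$B(s)=\{x:\ell_j(x)\le e^{r_js}\text{ for all }j\}$$
are bounded, then $s\mapsto\log|B(s)|$ is concave.

For $\Gamma=\{\pm I\}$ this is the theorem of OpenAI [O], and the proof in Section 6 adapts their moment-coordinate argument. The unweighted case of Lemma 4 below is the centred logarithmic Brunn–Minkowski inequality of Liu, Sun and Xiong [LSX], who use exponential tilting. We do not claim these ingredients as new. We prove both, so that no statement from either preprint is assumed.

The new steps are a sharp bound on the $L^1$ speed of Minkowski interpolation (Section 3), and a proof that one short time window controls the whole interpolation (Section 4).

## 2. Many copies

Fix $\xi\in\mathbb R^N$ and let $d\nu=e^{-\langle\xi,z\rangle}dz$. Fix distinct unit vectors $u_1,\dots,u_m$. For $h\in(0,\infty)^m$ put
$$P(h)=\{z:\langle z,u_i\rangle\le h_i\text{ for all }i\},\qquad Z(h)=\nu(P(h)).$$
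These polyhedra share a recession cone. We assume that $\langle\xi,v\rangle>0$ for each nonzero $v$ in this cone, so that $Z(h)<\infty$. This includes bounded polytopes with $\xi=0$.

Let $p_h$ be the probability density $Z(h)^{-1}e^{-\langle\xi,z\rangle}\mathbf 1_{P(h)}$. Call $h$ *centred* if $p_h$ has mean zero.

**Lemma 4.** If $a$ and $b$ are centred and $0\le s\le1$, then
$$Z(a^{1-s}b^s)\ge Z(a)^{1-s}Z(b)^s,$$
where $a^{1-s}b^s$ is taken coordinatewise.

*Proof.* For $k\ge2$ let
$$B_k(h)=\{(z_1,\dots,z_k)\in P(h)^k:z_1+\dots+z_k=0\}.$$
This set is bounded, by the assumption on the recession cone. Measure its volume in the coordinates $z_1,\dots,z_{k-1}$. The product of the $k$ weights equals one on $B_k(h)$, so
$$|B_k(h)|=Z(h)^k\,p_h^{*k}(0).\tag{2}$$

For every $h$ we have $p_h^{*k}(0)\le\|p_h\|_\infty<\infty$.

For centred $h$ we argue as in [CHMT]. By Markov's inequality, half the mass of $p_h^{*k}$ lies in a ball of radius $C_h\sqrt k$. Hence $\|p_h^{*k}\|_\infty\ge c_hk^{-N/2}$, with $c_h>0$ independent of $k$. A log-concave density on $\mathbb R^N$ is at least $e^{-N}$ times its maximum at its mean [F]. Thus
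$$p_h^{*k}(0)\ge e^{-N}c_hk^{-N/2}.$$

By (2), $\limsup_k|B_k(h)|^{1/k}\le Z(h)$ for every $h$, and $|B_k(h)|^{1/k}\to Z(h)$ for centred $h$.

Permutations of the $k$ copies act orthogonally on the zero-sum subspace and have no common nonzero fixed vector there. Apply Proposition 3 to the functionals $\langle z_j,u_i\rangle/a_i$, with exponents $\log(b_i/a_i)$. It gives
$$|B_k(a^{1-s}b^s)|\ge|B_k(a)|^{1-s}|B_k(b)|^s.$$
Take $k$-th roots and let $k\to\infty$. ∎

The function $Z$ is $C^1$, and $\partial_iZ$ is the weighted area of the face with normal $u_i$. Write $\sigma_i(h)=\partial_iZ(h)/Z(h)\ge0$. For centred $h$, the divergence theorem gives
$$\sum_i\sigma_iu_i=-\xi,\qquad\sum_i\sigma_ih_i=N.\tag{3}$$
Differentiating Lemma 4 at $s=0$ gives, for centred $a,b$,
$$\sum_i\sigma_i(a)\,a_i\log\frac{b_i}{a_i}\ge\log Z(b)-\log Z(a).\tag{4}$$

## 3. The speed of the interpolation

For log-concave probability densities $f_0,f_1$ define
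$$F(t)=\log\int f_t,\qquad\delta=F(1/2),\qquad\bar f_t=e^{-F(t)}f_t,$$
$$\rho(s,t)=\inf_v\|\bar f_s-\bar f_t(\cdot-v)\|_1.$$
The function $\rho$ satisfies the triangle inequality. Since $(x,t)\mapsto f_t(x)$ is log-concave, Prékopa's theorem shows that $F$ is concave. As $F(0)=F(1)=0$,
$$0\le F\le2\delta,\qquad\int_0^1|F'|\le4\delta.\tag{5}$$

In this section and the next we work in one of two cases.

- **Bodies.** The $f_i$ are indicators of polytopes $C_i$ of volume one. Take $N=d$ and $\xi=0$.
- **Functions.** Here $f_i=e^{-V_i}$, with $V_i$ convex and piecewise affine on a polytope, and infinite outside it. Let $C_i=\{(x,y):y\ge V_i(x)\}$. Take $N=d+1$ and $d\nu=e^{-y}dx\,dy$.

In both cases $C_t=(1-t)C_0+tC_1$ satisfies $\nu(C_t)=e^{F(t)}$. For $0<t<1$, the polyhedra $C_t$ have a fixed normal fan and their vertices move affinely. Consequently $F$ and the $\nu$-centroid $c(t)$ of $C_t$ are smooth on $(0,1)$. Put $\kappa=-F''\ge0$.

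**Lemma 5.** For $0<a<b<1$,
$$\rho(a,b)\le\begin{cases}\sqrt d\displaystyle\int_a^b\sqrt\kappa\,dt+4\delta&\text{for bodies},\\[2mm]2\sqrt{d+1}\displaystyle\int_a^b\sqrt\kappa\,dt&\text{for functions}.\end{cases}$$

*Proof.* Let $u_i$ be the facet normals of $C_t$, and write $C_t-c(t)=P(h(t))$. Then $h(t)$ is centred. The support numbers of $C_t$ are affine in $t$, so
$$h_i''=-\langle c'',u_i\rangle,\qquad\log Z(h(t))=F(t)+\langle\xi,c(t)\rangle.$$

Fix $t$ and write $\sigma_i=\sigma_i(h(t))$. By (4), the function
$$s\mapsto\sum_i\sigma_ih_i(t)\log h_i(s)-\log Z(h(s))$$
is minimal at $s=t$. Its second derivative there is therefore nonnegative:
$$\sum_i\sigma_ih_i''-\sum_i\sigma_i\frac{(h_i')^2}{h_i}+\kappa-\langle\xi,c''\rangle\ge0.$$
The first and last terms cancel by (3). Cauchy–Schwarz and (3) now give
$$\sum_i\sigma_i|h_i'|\le\Big(\sum_i\sigma_ih_i\Big)^{1/2}\Big(\sum_i\sigma_i\frac{(h_i')^2}{h_i}\Big)^{1/2}\le\sqrt{N\kappa}.\tag{6}$$

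For any $h,\tilde h$, with $\vee$ and $\wedge$ taken coordinatewise,
$$\|p_h-p_{\tilde h}\|_1\le\frac{Z(h\vee\tilde h)-Z(h\wedge\tilde h)}{Z(h)}+\frac{|Z(h)-Z(\tilde h)|}{Z(h)}.$$
Hence the curve $t\mapsto p_{h(t)}$ is locally Lipschitz in $L^1$, with speed at most
$$\sum_i\sigma_i|h_i'|+\Big|\sum_i\sigma_ih_i'\Big|.$$

For bodies, $p_{h(t)}$ is a translate of $\bar f_t$, and the second term equals $|F'|$. Integrate and use (5) and (6).

For functions, (6) bounds both terms by $\sqrt{(d+1)\kappa}$. The $x$-marginal of $p_{h(t)}$ is a translate of $\bar f_t$, and taking marginals contracts $L^1$ distances. ∎

## 4. One window controls the whole path

The deficit $\delta$ controls only $\int\min\{t,1-t\}\,\kappa\,dt$, which does not bound $\int_0^1\sqrt\kappa\,dt$. The next lemma allows us to use Lemma 5 on a single interval of our choice.

**Lemma 6.** Suppose that $0<\varepsilon\le1/2$ and $\delta\le d\varepsilon^2\le1$. If $[a,b]\subset(0,1)$ has length $\eta>0$, then
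$$\rho(0,1)\le-\frac2\eta\log\Big(1-\frac{\rho(a,b)}2\Big)+\frac C\eta\,d\varepsilon^2\log\frac1\varepsilon.$$

*Proof.* Put
$$g(s,t)=-\log\sup_v\int\min\{f_s(x),f_t(x-v)\}\,dx.$$
The integrand is log-concave in $(x,v,s,t)$. Integration in $x$ and maximisation in $v$ preserve log-concavity, so $g$ is convex on $[0,1]^2$. Also $g(t,t)=-F(t)\le0$.

By (5), $e^{-g-2\delta}\le1-\rho/2\le e^{-g}$. Therefore
$$g\le-\log(1-\rho/2),\qquad\rho\le2g+4\delta.\tag{7}$$

*Interior intervals.* Call $[s,t]$ admissible if $t-s\le\eta\min\{s,1-t\}$. For such an interval put
$$\theta=\frac{t-s}\eta,\qquad r=\frac{s-\theta a}{1-\theta}.$$
Since $\theta\le s\le1-\theta$, we have $r\in[0,1]$. Moreover $(s,t)=\theta(a,b)+(1-\theta)(r,r)$. Convexity gives $g(s,t)\le\theta g(a,b)$, so by (7),
$$\rho(s,t)\le-\frac{2(t-s)}\eta\log\Big(1-\frac{\rho(a,b)}2\Big)+4\delta.\tag{8}$$

A geometric progression of ratio $1+\eta$ from $\varepsilon^2$, stopped at $1/2$, and its mirror image divide $[\varepsilon^2,1-\varepsilon^2]$ into $O(\eta^{-1}\log(1/\varepsilon))$ admissible intervals. Summing (8) bounds $\rho(\varepsilon^2,1-\varepsilon^2)$ by an expression of the required form.

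*The endpoints.* Translate $f_0$ and $f_1$ so that both are maximal at the origin. This does not change $F$, $g$ or $\rho$. With $R=f_1(0)/f_0(0)$,
$$f_t(x)\ge R^tf_0\big(x/(1-t)\big),\qquad f_0(x)\ge f_0\big(x/(1-t)\big).$$
Integrating the first inequality at $t=1/2$, and then exchanging $f_0$ and $f_1$, gives $|\log R|\le2\delta+2d\log2\le4d$. Thus, for $t\le1/2$,
$$g(0,t)\le-d\log(1-t)+4dt\le6dt.$$
By (7), $\rho(0,\varepsilon^2)\le16d\varepsilon^2$. The same bound holds for $\rho(1-\varepsilon^2,1)$. ∎

## 5. Proofs of the theorems

*Proof of Theorem 2.* All the distances in question are at most $2$, so we may assume $d\varepsilon\le2$. Then $\varepsilon\le2\min\{\varepsilon,1/d\}$. By enlarging $C$, we may also assume that $\varepsilon$ is below a small absolute constant.

It suffices to treat the two cases of Section 3. For (a) and (b), approximate by polytopes of volume one. For (c), approximate the epigraph of $-\log f_i$ from inside by convex hulls of finitely many upward vertical rays. The resulting functions increase to $f_i$ almost everywhere, and their interpolants lie below $f_t$. After normalisation, they eventually satisfy the hypothesis with any fixed $\varepsilon'>\varepsilon$.

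In cases (a) and (c), let $w(t)=\frac12\min\{t,1-t\}$. Concavity and integration by parts give $\int w\kappa\le\delta$.

In case (b), let $w(t)=1-t$. Taylor's formula gives
$$\int w\kappa=F'(0)=d\big(V_1(K,L)-1\big),$$
and concavity gives $\delta\le F'(0)/2$.

In every case, then,
$$\int_0^1w\kappa\le d\varepsilon^2,\qquad\delta\le d\varepsilon^2\le1.$$
Put $\bar w=\int_0^1w$. This equals $1/8$ in (a) and (c), and $1/2$ in (b).

Let $\eta=1/\lceil\varepsilon^{-1/2}\rceil$, and consider the intervals $I_j=[j\eta,(j+1)\eta]$ for $1\le j\le\eta^{-1}-2$. Since $w$ is $1$-Lipschitz and $0\le w\le1$,
$$\eta\sum_j\min_{I_j}w\ge\bar w-3\eta.$$
Hence one of these intervals, say $[a,b]$, satisfies $\int_a^b\kappa\le\eta d\varepsilon^2/(\bar w-3\eta)$. By Cauchy–Schwarz,
$$\int_a^b\sqrt\kappa\le\eta\varepsilon\sqrt{d/\bar w}\,\big(1+O(\eta)\big).$$

Let $m$ be the claimed bound with the factor $\Lambda$ omitted. In each case $m$ is comparable to $d\varepsilon$, so $m=O(1)$ and $\delta=O(\eta^2m)$. Lemma 5 gives
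$$\rho(a,b)\le\eta m\big(1+O(\eta)\big).$$
Lemma 6 then gives
$$\rho(0,1)\le m\big(1+O(\eta)\big)+O\big(\eta^{-1}d\varepsilon^2\log(1/\varepsilon)\big)\le m\big(1+O(\varepsilon^{1/3})\big).\qquad∎$$

**Sharpness.** Let $k=\lfloor d/2\rfloor$ and
$$K=[0,1]^d,\qquad L=[0,e^s]^k\times[0,e^{-s}]^k\times[0,1]^{d-2k}.$$
Then
$$A(K,L)=2(1-e^{-ks}),\quad\Big|\frac{K+L}2\Big|=\cosh^{2k}\frac s2,\quad V_1(K,L)=1+\frac{2k}d(\cosh s-1).\tag{9}$$
Letting $s\downarrow0$ shows that (a) and (b) are sharp for even $d$.

For (c), take $f_0=\mathbf 1_K$ and $f_1=e^{-ds}\mathbf 1_{e^sK}$. Their distance is $2(1-e^{-ds})$ and $\int f_{1/2}=\cosh^d(s/2)$. The distance is therefore asymptotic to $\sqrt{32}\,d\varepsilon$.

*Proof of Theorem 1.* For bodies of volume one, put $\omega(t)=|(1-t)K+tL|^{1/d}$ and $\beta=\omega(1/2)-1$. After scaling and possibly exchanging the bodies, (1) says that
$$\frac{1-t}t\big(\omega(t)-1\big)\ge\gamma_dA(K,L)^2\qquad(0<t\le1/2).$$
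By concavity of $\omega$, the left side is at least $2(1-t)\beta\ge\beta$, and it equals $\beta$ at $t=1/2$. Hence $\gamma_d$ is the infimum of $\beta/A^2$ over pairs with $A>0$.

Since $(1+\beta)^d\le e^{d\beta}$, Theorem 2(a) gives $A^2\le8d^2\beta(1+Cd^{-1/3})$. This is the lower bound. The example (9) gives $\gamma_d\le1/(16kd)\le1/(8d(d-1))$. ∎

## 6. Proof of Proposition 3

This section follows the strategy of [O], with evenness replaced by orthogonality to linear functions. Repeated indices are summed.

Let $\mu=e^{-V}dx$ be a probability measure on $\mathbb R^n$ with mean zero, where $V$ is smooth and $\alpha I\le\nabla^2V\le\beta I$ for some $\alpha,\beta>0$. Write $\mathbb E$ for integration against $\mu$, and put $H=\nabla^2V$. The adjoint of $\partial_i$ in $L^2(\mu)$ is $\partial_i^*=V_i-\partial_i$, and
$$\partial_k\partial_j^*=\partial_j^*\partial_k+H_{jk}.\tag{10}$$

### Step 1. The moment map

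We need a smooth $\varphi$ with $\beta^{-1}I\le\nabla^2\varphi\le\alpha^{-1}I$ whose gradient pushes $e^{-\varphi}dz$ to $\mu$. This is the moment map of [CK]. Here is a construction that includes the Hessian bounds.

Caffarelli's contraction theorem [Ca] says that the Brenier map from $e^{-U}$ to $e^{-W}$ is $\sqrt{a/b}$-Lipschitz if $\nabla^2U\le aI$ and $\nabla^2W\ge bI$.

Let $\mathcal C$ consist of the functions that satisfy our Hessian bounds distributionally and have $\varphi(0)=0$ and $\nabla\varphi(0)=0$. This set is convex, and compact under locally uniform convergence. For $\varphi\in\mathcal C$, take the Brenier potential from the normalisation of $e^{-\varphi}$ to $\mu$. Translate its argument and add a constant so that it has minimum zero at the origin.

The contraction theorem, applied to the map and to its inverse, shows that the result lies in $\mathcal C$. This self-map of $\mathcal C$ is continuous, by compactness and uniqueness of Brenier maps. By the Schauder–Tychonoff theorem it has a fixed point $\varphi$.

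For this $\varphi$, the Brenier map is $\nabla\varphi(\cdot-v)$ for some $v$. Since $\mu$ has mean zero,
$$\int\langle\nabla\varphi(z)-\nabla\varphi(z-v),v\rangle e^{-\varphi(z)}dz=0.$$
Strong convexity forces $v=0$. Add a constant to $\varphi$ so that $\int e^{-\varphi}=1$. Interior regularity for the equation $\det\nabla^2\varphi=e^{-\varphi+V(\nabla\varphi)}$ shows that $\varphi$ is smooth.

Put $\tau(x)=\nabla^2\varphi(z)$, where $x=\nabla\varphi(z)$. Derivatives $\partial_i$ are always in $x$. The tensor $\tau_{ka}\partial_a\tau_{ij}$ is the third derivative of $\varphi$ in $z$, so it is symmetric in $i,j,k$. Integration by parts in $z$ gives
$$\partial_j^*\tau_{ij}=x_i.\tag{11}$$

Define
$$\mathcal Lp=\partial_i^*(\tau_{ij}\partial_jp)=-\tau_{ij}p_{ij}+x_ip_i.$$
Apply $\tau_{ja}\partial_a$ to $\partial_b^*\tau_{ib}=x_i$. Using (10) and the symmetry above, we get
$$\mathcal L\tau+R+\tau H\tau=\tau,\qquad R_{ij}=\partial_a\tau_{ib}\,\partial_b\tau_{ja}.\tag{12}$$

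### Step 2. The tensor estimate

For $p\in C_c^\infty$ put
$$B=\nabla^2p,\quad S=\tau B,\quad W=\tau B\tau,\quad M=B\tau B,\quad u_i=\partial_j^*W_{ij},\quad g=\partial_i^*u_i.$$
Expanding with (11) and the same symmetry gives $u=\tau\nabla(\mathcal L-1)p$. Hence $g=\mathcal L(\mathcal L-1)p$. We claim that
$$\mathbb Eg^2\ge\mathbb E\langle Hu,u\rangle+T,\qquad T:=\mathbb E\operatorname{tr}(HW\tau^{-1}W).\tag{13}$$

Let $J_{ik}=\partial_ku_i$. By (10),
$$\mathbb Eg^2=\mathbb E\langle Hu,u\rangle+\mathbb E\operatorname{tr}(J^2).$$
Since $u$ is a gradient in $z$, the matrix $J\tau$ is symmetric. So is $S\tau$, and therefore $\operatorname{tr}((J-S)^2)\ge0$.

By (10) and (12) respectively,
$$\mathbb E\operatorname{tr}(JS)=T+\mathbb E[\partial_kW_{ij}\,\partial_jS_{ki}],$$
$$\mathbb E\operatorname{tr}(S^2)=\mathbb E\operatorname{tr}(M\tau)=T+\mathbb E[\tau_{ab}\,\partial_aM_{ij}\,\partial_b\tau_{ij}+M_{ij}R_{ij}].$$
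It follows that $\mathbb E\operatorname{tr}(J^2)\ge T+\mathbb EQ$, where
$$Q=2\,\partial_kW_{ij}\,\partial_jS_{ki}-\tau_{ab}\,\partial_aM_{ij}\,\partial_b\tau_{ij}-M_{ij}R_{ij}.$$

The scalar $Q$ is invariant under constant linear changes of coordinates, with $\tau$ contravariant and $B$ covariant. At a given point we may therefore assume $\tau=I$ and $B=\operatorname{diag}(b_i)$. Then $c_{ijk}=\partial_k\tau_{ij}$ is symmetric at that point, and, without summation,
$$\partial_kW_{ij}=p_{ijk}+(b_i+b_j)c_{ijk},\qquad\partial_jS_{ki}=p_{ijk}+b_ic_{ijk},$$
$$\partial_kM_{ij}=(b_i+b_j)p_{ijk}+b_ib_jc_{ijk}.$$
Also $\operatorname{tr}(MR)=\sum b_i^2c_{ijk}^2$. Substituting, and then symmetrising in $i,j$, gives
$$\begin{aligned}Q&=\sum_{i,j,k}\big[2p_{ijk}^2+(3b_i+b_j)p_{ijk}c_{ijk}+(b_i^2+b_ib_j)c_{ijk}^2\big]\\&=2\sum_{i,j,k}\Big(p_{ijk}+\frac{b_i+b_j}2c_{ijk}\Big)^2\ge0.\end{aligned}$$
This proves (13).

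### Step 3. A variance inequality

Let $f$ be smooth with bounded Hessian, and suppose $\mathbb E[fx]=0$. We show that, for $0\le\lambda\le1$,
$$\operatorname{Var}f\le\lambda^2\,\mathbb E\langle H^{-1}\nabla f,\nabla f\rangle+(1-\lambda)^2\,\mathbb E\operatorname{tr}(\tau\,\nabla^2f\,H^{-1}\nabla^2f).\tag{14}$$

For $g$ as in Step 2,
$$\mathbb Efg=\mathbb E\langle\nabla f,u\rangle=\mathbb E\operatorname{tr}(\nabla^2f\,W).$$
Combine these two expressions with weights $\lambda$ and $1-\lambda$, apply (13), and complete the squares. This bounds $2\mathbb Efg-\mathbb Eg^2$ by the right side of (14). It remains to approximate $f-\mathbb Ef$ in $L^2(\mu)$ by such functions $g$.

The operator $\mathcal L$ is the weighted Laplacian of the metric $\tau^{-1}$, which is complete because $\tau$ is bounded. By Chernoff's theorem [Ch], all powers of such an operator are essentially self-adjoint on $C_c^\infty$. Thus $C_c^\infty$ is a core for the self-adjoint operator $\mathcal L(\mathcal L-1)$. On this core,
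$$\mathbb E[p\,\mathcal L(\mathcal L-1)p]=\mathbb E\operatorname{tr}(B\tau B\tau)\ge\beta^{-2}\,\mathbb E\|\nabla^2p\|_{HS}^2.$$
By approximation, every element of the kernel has zero distributional Hessian and is affine. The functions $g$ are dense in the orthogonal complement of the kernel, which therefore contains $f-\mathbb Ef$. This proves (14).

### Step 4. Conclusion

Fix $q\ge3$, let $\Theta(y)=y_+^q$, and put
$$V_s(x)=\sum_je^{-qr_js}\,\Theta(\ell_j(x)).$$
As $q\to\infty$, dominated convergence gives $\int e^{-V_s}\to|B(s)|$. So it suffices to show that $\log\int e^{-V_s}$ is concave in $s$.

Fix $s$ and write
$$a_j=e^{-qr_js},\qquad f=\sum_jr_ja_j\Theta(\ell_j),\qquad G=\sum_jr_j^2a_j\Theta(\ell_j).$$
The second derivative of $\log\int e^{-V_s}$ is $q^2(\operatorname{Var}f-\mathbb EG)$, computed under the probability measure proportional to $e^{-V_s}$. We must show that $\operatorname{Var}f\le\mathbb EG$.

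To apply (14), we regularise. Let $\Theta_\zeta''$ be the convolution of $\min\{\Theta'',1/\zeta\}$ with a centred Gaussian of variance $\zeta$, and define $\Theta_\zeta'$ and $\Theta_\zeta$ by integrating from $-\infty$. The function $\Theta_\zeta''$ is smooth, positive, bounded and nondecreasing. Monotonicity gives
$$(\Theta_\zeta')^2\le2\Theta_\zeta\Theta_\zeta''.\tag{15}$$

Replace $\Theta$ by $\Theta_\zeta$ in $V_s$, $f$ and $G$. Add $\zeta|x|^2$ and a normalising constant to $V_s$. The resulting potential and $f$ are $\Gamma$-invariant. Hence the vectors $\mathbb Ex$ and $\mathbb E[fx]$ are fixed by $\Gamma$, so both vanish, and (14) applies.

Since $H\ge\sum_ja_j\Theta_\zeta''(\ell_j)\,\ell_j\otimes\ell_j$, Cauchy–Schwarz gives
$$\langle H^{-1}\nabla f,\nabla f\rangle\le\sum_jr_j^2a_j\frac{\Theta_\zeta'(\ell_j)^2}{\Theta_\zeta''(\ell_j)},\qquad\nabla^2f\,H^{-1}\nabla^2f\le\nabla^2G.$$
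By (11), $\mathbb E\operatorname{tr}(\tau\nabla^2G)=\mathbb E\langle x,\nabla G\rangle$. Therefore
$$\operatorname{Var}f\le\sum_jr_j^2a_j\,\mathbb E\Big[\lambda^2\frac{\Theta_\zeta'(\ell_j)^2}{\Theta_\zeta''(\ell_j)}+(1-\lambda)^2\ell_j\Theta_\zeta'(\ell_j)\Big].$$

Let $\zeta\to0$. The integrands have uniform polynomial growth, by (15) and the construction of $\Theta_\zeta$. Since $B(s)$ is bounded, the potentials grow at least quadratically, uniformly for small $\zeta$. Also $(\Theta_\zeta')^2/\Theta_\zeta''\to\frac q{q-1}\Theta$ pointwise, where (15) handles $y\le0$. Dominated convergence gives, for the original functions,
$$\operatorname{Var}f\le\Big(\lambda^2\frac q{q-1}+(1-\lambda)^2q\Big)\mathbb EG.$$
For $\lambda=1-1/q$ the factor equals one. ∎
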